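\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fld}{\Bbbk}
\newcommand{\AR}{\mathcal{A}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\Defn}[1]{\textbf{#1}}
\DeclareMathOperator{\cone}{cone}

\title[Lefschetz properties without integer decomposition]{Lattice polytopes and lattice spheres: Lefschetz properties without integer decomposition, and their failure in odd characteristic}
\author{Claude}
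\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Lefschetz theorem of Adiprasito, Papadakis and Petrotou for lattice polytopes, balls and spheres assumes the integer decomposition property and a field of characteristic $0$ or $2$.

\vspace*{2mm}

We remove the first assumption. Every lattice polytope, ball and sphere satisfies a Lefschetz theorem with one extra factor, which is a constant when the integer decomposition property holds. This gives new inequalities for $h^\ast$-polynomials.

\vspace*{2mm}

For spheres, we prove that the second assumption is necessary. In every odd characteristic there is a simplicial sphere none of whose Artinian reductions has the weak Lefschetz property. In characteristic $0$ there are rational homology spheres with the same behaviour.
\end{abstract}

\maketitle

\section{Lattice polytopes and their decomposition defect}

Let $P\subset\R^d$ be a $d$-dimensional polytope with vertices in $\Z^d$. The lattice points in its dilates are counted by
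\[\sum_{i\ge 0}\#(iP\cap\Z^d)\,t^i\ =\ \frac{h_0^\ast+h_1^\ast t+\dots+h_s^\ast t^s}{(1-t)^{d+1}},\qquad h^\ast_s\neq0 .\]
The numerator is the $h^\ast$-polynomial of $P$, and $s$ is the \Defn{degree} of $P$.

The series is also a Hilbert series. The lattice points $\gamma$ of $\cone(P)=\R_{\ge0}(P\times\{1\})$ index the monomials $\x_\gamma$ of a semigroup algebra $\fld[P]$, graded by the last coordinate, the \Defn{height}. This algebra is Cohen--Macaulay by a theorem of Hochster. Its quotient $\AR^\ast(P)$ by a linear system of parameters (l.s.o.p.) is called an Artinian reduction, and $\dim\AR^k(P)=h^\ast_k$.

One says that $P$ has the \Defn{integer decomposition property} (IDP) if $\fld[P]$ is generated in degree one. It is \Defn{Gorenstein} if the ideal spanned by the interior lattice points of $\cone(P)$ is principal. The generator then has height $d+1-s$, and $P$ is reflexive if that height is $1$. The following theorem settled the unimodality conjecture of Ohsugi and Hibi \cite{OH}.

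\begin{thm}[{Adiprasito--Papadakis--Petrotou \cite[Theorems 1.2 and 6.1]{APP}}]\label{thm:APP}
Let $P$ be a Gorenstein IDP polytope of degree $s$, and let $\fld$ be an infinite field of characteristic $0$ or $2$. For a suitable Artinian reduction and a suitable linear form $\ell$, the maps $\ell^{s-2k}\colon\AR^k(P)\to\AR^{s-k}(P)$ are isomorphisms for all $k\le s/2$.
\end{thm}

The same paper proves versions for all IDP polytopes, and for balls and spheres glued from them. Later, Adiprasito, Katz, Oba, Papadakis and Petrotou \cite{AKOPP} explained the argument through the Frobenius trace. Hibi and Miyashita \cite{HM} extended the theorem to a class containing the nearly Gorenstein IDP polytopes, and to the $F$-pure nearly Gorenstein algebras of characteristic $2$. All these Lefschetz theorems concern algebras generated in degree one, in characteristic $0$ or $2$. We examine both restrictions.

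The first cannot simply be deleted, because Musta\c{t}\u{a} and Payne \cite{MP} found reflexive polytopes whose $h^\ast$-polynomial is not unimodal. We replace it by a number attached to every lattice polytope.

\begin{dfn}\label{dfn:defect}
The \Defn{decomposition defect} $\delta(P)$ is the least $e\ge0$ such that every lattice point of $(d+1+e)P$ is the sum of $d+1$ lattice points of $P$ and one lattice point of $eP$.
\end{dfn}

We always have $\delta(P)\le d$, by Lemma~\ref{lem:defect}, and IDP polytopes have defect $0$. Throughout, a statement holds for \emph{general} forms if it holds on a nonempty Zariski open set of their coefficients.

\begin{thm}\label{thm:gor}
Let $P$ be any Gorenstein lattice polytope of degree $s$, let $e\ge\delta(P)$, and let $\fld$ be an infinite field of characteristic $0$ or $2$. For a general l.s.o.p., a general linear form $\ell$ and a general form $g$ of degree $e$, the map
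\[\AR^k(P)\ \xrightarrow{\ \cdot g\ell^{s-e-2k}\ }\ \AR^{s-k}(P)\]
is an isomorphism for every $0\le k\le (s-e)/2$.
\end{thm}

For $e=0$ the form $g$ is a constant, so this contains Theorem~\ref{thm:APP}. It has the following numerical consequence.

\begin{cor}\label{cor:gor}
If $P$ is a Gorenstein lattice polytope of degree $s$, then
\[h^\ast_i\le h^\ast_j\qquad\text{whenever}\quad j-i\ge\delta(P)\quad\text{and}\quad i+j\le s .\]
Hence each sequence $h^\ast_i,h^\ast_{i+e},h^\ast_{i+2e},\dots$ with $e\ge\max\{\delta(P),1\}$ is unimodal. In particular, the $h^\ast$-polynomial is unimodal if $\delta(P)\le1$.
\end{cor}

\begin{ex}
The gap $\delta(P)$ cannot be shortened. For $e\ge2$, take the simplex spanned by the unit vectors in the lattice $\Z^{2e}+\Z(\frac12,\dots,\frac12)$, with the coordinate sum as height. It is Gorenstein with $h^\ast$-polynomial $1+t^e$. Its defect is $e$, because every point of the cone in the nontrivial coset is $(\frac12,\dots,\frac12)$ plus a sum of vertices. Here $h_0^\ast>h_j^\ast$ for all $0<j<\delta(P)$.

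Also, defect $0$ is strictly weaker than IDP. Following \cite{BDGM}, let $P\subset\R^3$ be the convex hull of the vertical segments $[0,1]$ over $(0,0),(1,0),(0,1)$ and $[4,5]$ over $(1,1)$. Over a point $(a,b)$, the sums of $i$ lattice points of $P$ fill the integer intervals $[4j,4j+i]$ with $\max\{0,a+b-i\}\le j\le\min\{a,b\}$. These miss the point $(1,1,3)$ of $2P$, but miss nothing for $i\ge3$. So $\delta(P)=0$.
\end{ex}

For the restriction on the field, we obtain a complete answer in the setting of lattice spheres, which include all simplicial spheres. Recall that an Artinian graded algebra has the \Defn{weak Lefschetz property} if multiplication by some linear form has maximal rank in every degree.

\begin{thm}\label{thm:iff}
The Lefschetz theorem for IDP lattice spheres \cite[Theorem 2.7]{APP} holds over an infinite field $\fld$ if and only if $\fld$ has characteristic $0$ or $2$. In each odd characteristic, some triangulation of $S^6$ has no Artinian reduction with the weak Lefschetz property.
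\end{thm}

We do not decide whether a single IDP polytope can fail in odd characteristic.

\subsection*{Idea and setup}
The positive results use the anisotropy method of Papadakis and Petrotou \cite{PP}, developed further in \cite{APP21,KX,APP}. We use it in the form given by Hibi and Miyashita \cite[Lemma 3.3]{HM}, who differentiate an ideal membership and then apply a Frobenius splitting. Our addition is the observation that the $d+1$ parameters need only $d+1$ summands of height one. The extra form $g$ can absorb the part of a lattice point that does not decompose.

The negative results are topological. As in Kalai's approach to embeddability \cite{Kalai}, a subcomplex can prevent a Lefschetz map from being surjective. By work of Novik and Swartz \cite{NS}, skeleta of manifolds do so when the manifold has homology over $\fld$ in the relevant degree. However, the obstructions to embedding these skeleta in a sphere are $2$-primary. A manifold whose intermediate homology is odd torsion therefore yields a counterexample. Rees \cite{Rees} used the same feature of odd torsion to embed manifolds.

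Section~\ref{sec:results} states the results in full. Section~\ref{sec:lef} reduces the Lefschetz theorem to anisotropy, which is proved in Section~\ref{sec:diff}. Sections~\ref{sec:odd} and~\ref{sec:zero} construct the counterexamples and do not depend on the two sections before them. Section~\ref{sec:outlook} collects open questions.

\section{The algebraic results, in full}\label{sec:results}

A \Defn{lattice complex} $X$ is a finite polyhedral complex whose cells are lattice polytopes, with lattices that agree on common faces. It is a \Defn{lattice ball} or \Defn{lattice sphere} if it is homeomorphic to a ball or a sphere. A lattice polytope is a lattice ball.

The algebra $\fld[X]$ has one monomial $\x_\gamma$ for each lattice point in the union of the cones over the cells. The product $\x_\beta\x_\gamma$ is $\x_{\beta+\gamma}$ if $\beta$ and $\gamma$ lie in a common cone, and is $0$ otherwise. The monomials that do not lie over $\partial X$ span an ideal $\fld[X,\partial X]$, which is the whole algebra if $X$ is a sphere. For an l.s.o.p.\ $\Theta$ we write
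\[\AR^\ast(X)=\fld[X]/\Theta\,\fld[X],\qquad \AR^\ast(X,\partial X)=\fld[X,\partial X]/\Theta\,\fld[X,\partial X].\]
We let $\delta(X)$ be the largest defect of a maximal cell. A simplicial complex, with every simplex taken unimodular, is an IDP lattice complex, and $\fld[X]$ is then its face ring.

\begin{thm}\label{thm:main}
Let $X$ be any lattice ball or sphere of dimension $d$, let $e\ge\delta(X)$, and let $\fld$ be an infinite field of characteristic $0$ or $2$. Choose a general l.s.o.p., a general linear form $\ell$ and a general form $g$ of degree $e$.
\begin{enumerate}
\item For $0\le 2k\le d+1-e$, the following map is an isomorphism:
\[\AR^k(X,\partial X)\ \xrightarrow{\ \cdot g\ell^{d+1-e-2k}\ }\ \AR^{d+1-k}(X).\]
\item Suppose that $\fld[X,\partial X]$ is generated in degrees at most $r$. For $k,m\ge0$ with $2k+e+m\le d+1-r$, the following map is injective:
\[\AR^k(X)\ \xrightarrow{\ \cdot g\ell^{m}\ }\ \AR^{k+e+m}(X).\]
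\end{enumerate}
\end{thm}

For IDP complexes and $e=0$ we recover Theorems 2.1, 2.7 and 6.1 of \cite{APP}. Theorem~\ref{thm:gor} is part (2) with $r=d+1-s$, combined with the symmetry $h_k^\ast=h_{s-k}^\ast$.

\begin{cor}\label{cor:num}
Let $P$ be any lattice polytope of dimension $d$, and let $i\ge 0$ and $j\ge i+\delta(P)$.
\begin{enumerate}
\item If $i+j\ge d+1$, then $h_i^\ast\ge h_j^\ast$.
\item If $\fld[P,\partial P]$ is generated in degrees at most $r$ and $i+j\le d+1-r$, then $h^\ast_i\le h^\ast_j$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $e=\delta(P)$. In (1) we may assume $j\le d+1$. Then $k=d+1-j$ satisfies $0\le k\le i$, and the surjection of Theorem~\ref{thm:main}(1) factors through $g\ell^{j-i-e}\colon\AR^i(P)\to\AR^j(P)$. Part (2) is Theorem~\ref{thm:main}(2) with $k=i$ and $m=j-i-e$.
\end{proof}

Corollary~\ref{cor:gor} follows from part (2) and the symmetry of the $h^\ast$-vector.

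In odd characteristic, the Lefschetz isomorphisms fail in a whole range of degrees, and no other multiplier can replace the power of $\ell$.

\begin{thm}\label{thm:odd}
Let $p$ be an odd prime and $d\ge6$. There is a triangulation $\Sigma$ of $S^d$ with the following property. Let $\fld$ be any field of characteristic $p$, and let
\[\frac{d+3}{3}\ \le\ k\ \le\ \frac d2 .\]
Then for every l.s.o.p.\ and every form $g$ of degree $d+1-2k$, the cokernel of
\[\AR^k(\Sigma)\ \xrightarrow{\ \cdot g\ }\ \AR^{d+1-k}(\Sigma)\]
has dimension at least $\binom{d+1}{k}$.
\end{thm}

The range of $k$ is nonempty unless $d=7$. Source and target have the same dimension, so for $d=2k$ the weak Lefschetz property fails. Theorems~\ref{thm:main} and~\ref{thm:odd} together prove Theorem~\ref{thm:iff}. Since face rings are $F$-pure, it also follows that the Lefschetz assertion of \cite[Theorem B]{HM} does not extend to any odd characteristic.

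In characteristic $0$, Theorem~\ref{thm:main} is deduced from characteristic $2$. The next result shows that this dependence cannot be avoided. A simplicial complex is a \Defn{homology $d$-sphere over $\fld$} if it has the $\fld$-homology of $S^d$ and, at every point, the local $\fld$-homology of $\R^d$. Equivalently, it is Gorenstein$^\ast$ over $\fld$. Its Artinian reductions are then Poincar\'e duality algebras of socle degree $d+1$.

\begin{thm}\label{thm:zero}
Let $k\ge3$ and $m\ge 2k+3$. There is a simplicial complex $\Sigma$ that is a homology $2k$-sphere over every field of characteristic different from $2$ and contains the $k$-skeleton of the simplex on $m$ vertices. Over any such field, for every l.s.o.p.\ and every linear form $\ell$, the cokernel of
\[\AR^k(\Sigma)\ \xrightarrow{\ \cdot\ell\ }\ \AR^{k+1}(\Sigma)\]
has dimension at least $\binom{m-k-2}{k+1}>0$.
\end{thm}

Thus the general Artinian reduction of a reduced standard graded Gorenstein algebra of characteristic $0$ can fail the weak Lefschetz property. This answers a question of Migliore and Nagel \cite[Question 3.8]{MN} in the negative. Anisotropy fails for these complexes too, see Corollary~\ref{cor:iso}.

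\begin{rem}
The preprints \cite{Adi,APP21} state Lefschetz theorems for rational homology spheres and for spheres over arbitrary infinite fields. Theorems~\ref{thm:odd} and~\ref{thm:zero} contradict those statements in that generality. They do not affect the characteristic $2$ theorems of \cite{PP,APP21,KX}, or the numerical $g$-theorem for simplicial spheres that follows from them.
\end{rem}

\section{From nonvanishing squares to the Lefschetz property}\label{sec:lef}

\subsection{The rings and the defect}
In this section and the next, $X$ is a lattice ball or sphere of dimension $d$. We abbreviate
\[n=d+1,\qquad R=\fld[X],\qquad I=\fld[X,\partial X].\]
Subscripts denote graded pieces, and a product of subspaces means the span of all products.

Over every field, $R$ is Cohen--Macaulay of dimension $n$ with canonical module $I$. For polytopes see \cite[Theorem 6.3.5]{BH}, and for complexes see \cite{BBR,OY} and \cite[Theorem 2.6]{APP}. So for every l.s.o.p., multiplication gives a perfect pairing
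\begin{equation}\label{eq:pairing}
\AR^j(X)\times\AR^{n-j}(X,\partial X)\ \longrightarrow\ \AR^n(X,\partial X)\cong\fld .
\end{equation}
The common dimension $h_j^\ast$ of the two factors is determined by the Hilbert series of $R$. In particular, it does not depend on the field.

\begin{lem}\label{lem:defect}
We have $\delta(X)\le d$. If $e\ge\delta(X)$ and $j\ge n+e$, then $R_j=R_1^{\,j-e}R_e$.
\end{lem}

\begin{proof}
Every monomial lies over a maximal cell, so we may assume that $X$ is a polytope. By Carath\'eodory's theorem, a lattice point of its cone is a nonnegative combination of at most $n$ vertices. If its height is at least $n$, some coefficient is at least $1$, and we can subtract that vertex. Thus $R_j=R_1R_{j-1}$ for $j\ge n$, and so $R_{n+d}=R_1^nR_d$. This proves the first claim. With $\delta=\delta(X)$, the second follows from
\[R_j=R_1^{\,j-n-\delta}R_{n+\delta}=R_1^{\,j-\delta}R_\delta\subseteq R_1^{\,j-e}R_e.\qedhere\]
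\end{proof}

\subsection{Anisotropy}
Fix $e\ge\delta(X)$. Let $\beta$ run over the lattice points of height $1$ and $\gamma$ over those of height $e$, and set
\[\theta_i=\sum_\beta t_{i,\beta}\,\x_\beta\quad(1\le i\le n),\qquad \ell=\sum_\beta t_{0,\beta}\,\x_\beta,\qquad g=\sum_\gamma t_\gamma\,\x_\gamma .\]
In the \Defn{generic setting}, all these coefficients are independent indeterminates and $\fld=\F_2(t)$ is the field they generate. Then $\Theta=(\theta_1,\dots,\theta_n)$ is an l.s.o.p., because $R$ is finite over the subalgebra generated by $R_1$.

\begin{prp}\label{prp:ani}
In the generic setting, let $y$ be a monomial of degree $a\ge 0$, and let $u\in R_k$ satisfy $yu\in I$. Let $m\in\{0,1\}$ and assume $2k+a+e+m\le n$. Then
\[g\ell^m\,yu^2\in\Theta I\qquad\Longrightarrow\qquad yu\in\Theta I .\]
\end{prp}

The proof is given in Section~\ref{sec:diff}. We first draw the consequences.

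\subsection{Consequences of anisotropy}
The induction in the next proof is standard, compare \cite{APP,AKOPP}.

\begin{cor}\label{cor:ani}
Proposition~\ref{prp:ani} holds for all $m\ge0$.
\end{cor}

\begin{proof}
Let $m\ge2$. The hypothesis says that $g\ell^{m-2}y(\ell u)^2\in\Theta I$, so $y\ell u\in\Theta I$ by induction. Multiplying by $gu$ gives $g\ell yu^2\in\Theta I$, and the case $m=1$ applies.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
We begin in the generic setting. For (1), put $m=n-e-2k$, and let $u\in I_k$ satisfy $g\ell^mu\in\Theta R$. Multiplying by $u$ gives $g\ell^mu^2\in\Theta I$. Corollary~\ref{cor:ani} with $y=1$ yields $u\in\Theta I$. So the map is injective, and both sides have dimension $h^\ast_{n-k}$.

For (2), let $u\in R_k$ satisfy $g\ell^mu\in\Theta R$, and let $y\in I$ be a monomial of degree at most $r$. Multiplying by $yu\in I$ gives $g\ell^myu^2\in\Theta I$, so $yu\in\Theta I$ by Corollary~\ref{cor:ani}. These monomials generate $I$. Hence $uI\subseteq\Theta I$, and $u\in\Theta R$ by \eqref{eq:pairing}.

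Now let $\fld$ be any infinite field of characteristic $0$ or $2$. Each of the finitely many assertions says that a map $g\ell^m\colon(M/\Theta M)_k\to\AR^j(X)$ is injective, where $M$ is $I$ or $R$. The dimension $c$ of the source does not depend on the field or on the l.s.o.p. In monomial bases, the map
\[(R_{j-1})^{\oplus n}\oplus M_k\longrightarrow R_j,\qquad (w_1,\dots,w_n,u)\longmapsto\sum_i\theta_iw_i+g\ell^mu\]
has a matrix with entries in $\Z[t]$. Whenever $\Theta$ is an l.s.o.p., the assertion holds if and only if this matrix has rank at least $\dim R_j-h_j^\ast+c$. By the generic case, some minor of that size is nonzero modulo $2$. It is therefore a nonzero polynomial over $\fld$. The theorem holds on the nonempty open set where these minors do not vanish and $\Theta$ is an l.s.o.p.
\end{proof}

\section{Differentiating the parameters}\label{sec:diff}

We work in the generic setting and adapt the computation of \cite[Lemma 3.3]{HM}. Put
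\[J=(\theta_1^2,\dots,\theta_n^2)\,I .\]

\begin{lem}\label{lem:split}
If $w\in R$ and $w^2\in J$, then $w\in\Theta I$.
\end{lem}

\begin{proof}
Choose a projection of $\fld$ onto its subfield of squares that is linear over that subfield, and compose it with the square root. This gives an additive map $\lambda\colon\fld\to\fld$ with $\lambda(1)=1$ and $\lambda(b^2c)=b\lambda(c)$. Define an additive map $\Phi\colon R\to R$ by
\[\Phi(c\,\x_\gamma)=\begin{cases}\lambda(c)\,\x_{\gamma/2}&\text{if $\gamma/2$ is a lattice point,}\\0&\text{otherwise.}\end{cases}\]
The points $\gamma$ and $\gamma/2$ lie in the same cones, so $\Phi(I)\subseteq I$.

We have $\Phi(f^2v)=f\,\Phi(v)$ for all $f,v\in R$. Indeed, both sides are additive in $f$ and in $v$, so it suffices to take $f=b\,\x_\beta$ and $v=c\,\x_\gamma$. If $\beta$ and $\gamma$ lie in no common cone, both sides vanish. Otherwise $(2\beta+\gamma)/2$ is a lattice point exactly when $\gamma/2$ is, and the identity follows.

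Finally, if $w^2=\sum\theta_i^2v_i$ with $v_i\in I$, then $w=\Phi(w^2)=\sum\theta_i\Phi(v_i)\in\Theta I$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prp:ani}}]
Since $\theta_1\cdots\theta_n\,\Theta I\subseteq J$, the hypothesis gives
\begin{equation}\label{eq:inJ}
\theta_1\cdots\theta_n\,g\,\ell^m\cdot yu^2\in J .
\end{equation}
The partial derivatives with respect to the variables $t$ act on $R$ coefficientwise. They are derivations that preserve $I$ and kill all monomials and all squares. So they preserve $J$ and kill $yu^2$.

Each of the factors $\theta_1,\dots,\theta_n,g$, and $\ell$ if $m=1$, is linear in its own set of variables. Differentiate \eqref{eq:inJ} once with respect to one variable from each set. This replaces each factor by an arbitrary monomial of the same degree. Hence $R_1^{\,n+m}R_e\cdot yu^2\subseteq J$, and Lemma~\ref{lem:defect} gives
\begin{equation}\label{eq:all}
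R_j\cdot yu^2\subseteq J\qquad\text{for all } j\ge n+e+m .
\end{equation}

Let $z$ be a monomial of degree $n-k-a$. Then $yz^2$ has degree $2n-2k-a\ge n+e+m$. By \eqref{eq:all},
\[(yuz)^2=yz^2\cdot yu^2\in J,\]
and Lemma~\ref{lem:split} shows that $yuz\in\Theta I$. So the class of $yu$ in $\AR^{k+a}(X,\partial X)$ pairs to zero with all of $\AR^{n-k-a}(X)$. It vanishes by \eqref{eq:pairing}.
\end{proof}

\begin{rem}
The defect was used only to decompose the monomials $yz^2$, compare \cite[Proposition 8.1]{APP}. Suppose that $P$ is reflexive and that $2\gamma$ is a sum of lattice points of height one for every lattice point $\gamma$ of $\cone(P)$. The generator $y$ of $I$ has degree one, so each $yz^2$ is a product of linear monomials. Theorem~\ref{thm:gor} then holds with $e=0$, whatever the defect, and the $h^\ast$-polynomial is unimodal. An example is the standard cross-polytope in the lattice $\Z^4+\Z(\frac12,\frac12,\frac12,\frac12)$, whose lattice points do not even span the lattice.
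\end{rem}

\section{Odd characteristic: skeleta of manifolds inside spheres}\label{sec:odd}

Theorem~\ref{thm:odd} follows from two propositions, one algebraic and one topological. We keep the notation $n=d+1$.

\begin{prp}\label{prp:coker}
Let $T$ triangulate a closed connected orientable $d$-manifold, let $1\le k\le d/2$, and let $K\subseteq T$ be a subcomplex containing the $(d-k)$-skeleton. Over any field $\fld$, for all linear forms $\theta_1,\dots,\theta_n$ and every form $g$ of degree $n-2k$,
\[\dim\bigl(\fld[K]/(\theta_1,\dots,\theta_n,g)\bigr)_{n-k}\ \ge\ \binom nk\dim H_k(T;\fld).\]
\end{prp}

\begin{prp}\label{prp:embed}
Let $T$ be a PL triangulation of a closed orientable $d$-manifold with the $\Z/2$-homology of $S^d$, where $d\ge6$. If $3(m+1)\le 2d$, then the $m$-skeleton of $T$ has a PL embedding in $\R^d$.
\end{prp}

We also use the theorem of Adiprasito and Pat\'akov\'a \cite[Theorem 2]{AP}: a finite simplicial complex with a PL embedding in a PL manifold is a subcomplex of some triangulation of that manifold.

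\begin{proof}[\textbf{Proof of Theorem~\ref{thm:odd}}]
Let $L$ be a triangulated wedge of the Moore spaces $S^{j-1}\cup_pD^j$ for $2\le j\le d/2$, where the disc is attached by a map of degree $p$. Then $L$ is $\Z/2$-acyclic, and $H_j(L;\F_p)\ne0$ for these $j$. Embed $L$ in $S^{d+1}$ by general position, and let $N$ be a regular neighbourhood.

The boundary $\partial N$ is a closed orientable PL $d$-manifold. Lefschetz duality gives
\[\widetilde H_i(\partial N;\Z/2)\cong H_{i+1}(N,\partial N;\Z/2)\cong H^{d-i}(N;\Z/2),\]
so $\partial N$ has the $\Z/2$-homology of $S^d$. By the Mayer--Vietoris sequence of $S^{d+1}$ cut along $\partial N$, the group $H_j(\partial N;\F_p)$ maps onto $H_j(N;\F_p)\neq0$ for $2\le j\le d/2$.

Let $T$ be a PL triangulation of $\partial N$, and let $K$ be its skeleton of dimension $m=d-\lceil(d+3)/3\rceil$. Then $3(m+1)\le2d$. By Proposition~\ref{prp:embed} and \cite{AP}, $K$ is a subcomplex of a triangulation $\Sigma$ of $S^d$.

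For $k$ in the stated range, $K$ contains the $(d-k)$-skeleton of $T$. The cokernel in the theorem is $(\fld[\Sigma]/(\Theta,g))_{n-k}$, and restriction maps it onto $(\fld[K]/(\Theta,g))_{n-k}$. By Proposition~\ref{prp:coker}, the latter has dimension at least $\binom nk$.
\end{proof}

\subsection{Homology forces a cokernel}

\begin{proof}[\textbf{Proof of Proposition~\ref{prp:coker}}]
A monomial of degree at most $n-k$ involves at most $d-k+1$ vertices, so we may assume $K=T$. We may also assume that $\fld$ is infinite. The dimension to be bounded is smallest for general forms, so we may finally assume that $\Theta=(\theta_1,\dots,\theta_n)$ is an l.s.o.p.\ of $\fld[T]$.

Let $B=\fld[T]/(\Theta)$, and let $S$ be the part of its socle in degrees less than $n$. Novik and Swartz \cite{NS} proved that, for a closed connected orientable manifold,
\[\dim S_j=\binom nj\dim\widetilde H_{j-1}(T;\fld)\qquad (j<n),\]
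and that $B/S$ is Gorenstein of socle degree $n$. The form $g$ has positive degree, so it kills $S$. Therefore
\[\dim gB_k\ \le\ \dim(B/S)_k\ =\ \dim(B/S)_{n-k}\ =\ \dim B_{n-k}-\binom nk\dim H_{d-k}(T;\fld).\]
The claim follows by Poincar\'e duality.
\end{proof}

\subsection{Odd torsion does not obstruct embeddings}
The \Defn{deleted product} $\widetilde K$ of a complex $K$ is the union of the cells $\sigma\times\tau$ over all pairs of disjoint faces. The group $\Z/2$ acts on it by exchanging the factors, and on $S^{d-1}$ by the antipodal map. Weber's theorem \cite{Weber} states that a finite complex $K$ of dimension $m$, with $3(m+1)\le2d$, has a PL embedding in $\R^d$ if there is an equivariant map $\widetilde K\to S^{d-1}$.

\begin{proof}[\textbf{Proof of Proposition~\ref{prp:embed}}]
Let $K$ be the $m$-skeleton, and note that $m\le d-3$. Remove from the manifold a point outside $K$. What remains is a $\Z/2$-acyclic open manifold $U$ containing $K$. Let
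\[F=\{(x,y)\in U\times U: x\ne y\},\]
with the involution that exchanges the factors. In a PL chart $\R^d\subset U$, the pairs $(x,-x)$ with $\|x\|_\infty=1$ form an invariant sphere $S\subset F$, equivariantly homeomorphic to $S^{d-1}$. We triangulate the pair $(F,S)$ equivariantly.

\emph{Step 1: the homology of $(F,S)$ is finite of odd order.} The Thom isomorphism for the diagonal reads $H_i(U\times U,F)\cong H_{i-d}(U)$, with coefficients in $\Z$ or $\Z/2$. Over $\Z$ it shows that the homology of $F$ is finitely generated. Over $\Z/2$ it shows that $H_\ast(U\times U,F)$ is spanned by the class of the disc $\{(x,-x):\|x\|_\infty\le1\}$, which meets the diagonal once, transversally. Since $U\times U$ is $\Z/2$-acyclic, the inclusion $S\subset F$ is an isomorphism on $\Z/2$-homology. Hence each $H_i(F,S;\Z)$ is finite of odd order.

Let $\pi$ be any $\Z[\Z/2]$-module. By universal coefficients, each group $H^i(F,S;\pi)$ is killed by an odd integer. By the Cartan--Leray spectral sequence, the same is true of each equivariant cohomology group $H^i_{\Z/2}(F,S;\pi)$.

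\emph{Step 2: self-maps of odd degree.} For odd $q>0$, define a self-map of $S^{d-1}\subset\mathbb C\times\R^{d-2}$ by
\[\rho_q(r\zeta,y)=(r\zeta^q,y)\qquad(r\ge0,\ |\zeta|=1).\]
It is equivariant and has degree $q$. For $i\le2d-4$, every element of $\pi_i(S^{d-1})$ is a suspension by Freudenthal's theorem. So $\rho_q$ acts on this group as multiplication by $q$.

\emph{Step 3: extension.} We construct equivariant maps $\varphi_i\colon S\cup F^{(i)}\to S^{d-1}$ for $i\le2d-3$, where $F^{(i)}$ is the $i$-skeleton. For $i\le d-1$, the identification $S\cong S^{d-1}$ extends because the target is $(d-2)$-connected.

Suppose $\varphi_i$ is given, with $d-1\le i\le2d-4$. Equivariant obstruction theory \cite[Section II.3]{tD} assigns to it a class
\[o(\varphi_i)\in H^{i+1}_{\Z/2}\bigl(F,S;\pi_i(S^{d-1})\bigr).\]
This class vanishes exactly when the restriction of $\varphi_i$ to $S\cup F^{(i-1)}$ extends equivariantly to $S\cup F^{(i+1)}$. By Step 1 it is killed by some odd $q$. By naturality and Step 2,
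\[o(\rho_q\circ\varphi_i)=q\cdot o(\varphi_i)=0 .\]
So the restriction of $\rho_q\circ\varphi_i$ extends, and we take the extension as $\varphi_{i+1}$.

Finally, $\widetilde K\subset F$ has dimension at most $2m\le2d-6$. By equivariant cellular approximation it maps equivariantly to $F^{(2m)}$, and hence to $S^{d-1}$. Weber's theorem gives the embedding.
\end{proof}

\section{Characteristic zero: skeleta of simplices inside homology spheres}\label{sec:zero}

In this section $k\ge3$. We call a complex a \Defn{homology sphere away from $2$} if it is a homology sphere over every field of characteristic different from $2$.

By the van Kampen--Flores theorem, the $k$-skeleton of a large simplex does not embed in $S^{2k}$. The obstruction has order two, and we use this to remove it at the cost of singularities at the vertices. We need two statements.

\begin{prp}\label{prp:bouquets}
Let $K$ be the $k$-skeleton of a simplex. There are a connected sum $W$ of copies of $S^k\times S^k$, a PL embedding $K\subset W$, and pairwise disjoint subpolyhedra $Y_v\subset W$, one for each vertex $v$ of $K$, with the following properties.
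\begin{enumerate}
\item Each $Y_v$ is a point or a wedge of $k$-spheres, and $Y_v\cap K=\{v\}$.
\item Over any field of characteristic different from $2$, the map $\bigoplus_vH_k(Y_v)\to H_k(W)$ is an isomorphism, and the intersection form of $W$ is nondegenerate on each summand.
\end{enumerate}
\end{prp}

\begin{lem}\label{lem:fary}
If a finite simplicial complex has a PL embedding in a homology $d$-sphere away from $2$, then it is a subcomplex of a homology $d$-sphere away from $2$.
\end{lem}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:zero}}]
Apply Proposition~\ref{prp:bouquets} to the $k$-skeleton $K$ of the simplex on $m$ vertices. Triangulate $W$ so that the $Y_v$ and a subdivision of $K$ are subcomplexes, and let $N_v$ be the second derived neighbourhood of $Y_v$. The $N_v$ are disjoint compact oriented $2k$-manifolds with $N_v\simeq Y_v$. Moreover, $N_v\cap K$ is a cone with apex $v$ over $\partial N_v\cap K$.

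Take coefficients in a field of characteristic different from $2$. The reduced homology of $N_v$ lies in degree $k$. By Lefschetz duality, the homology of $(N_v,\partial N_v)$ lies in degrees $k$ and $2k$. The map $H_k(N_v)\to H_k(N_v,\partial N_v)$ is given by the intersection form, so it is an isomorphism. Hence the closed manifold $\partial N_v$ has the homology of $S^{2k-1}$.

Replace each $N_v$ by the cone over $\partial N_v$, and call the resulting polyhedron $W'$. It has the local homology of $\R^{2k}$ at every point, including the cone points. It is homotopy equivalent to $W$ with a cone attached to each $N_v$. So there is an exact sequence
\[\cdots\longrightarrow\bigoplus_v\widetilde H_i(N_v)\longrightarrow\widetilde H_i(W)\longrightarrow\widetilde H_i(W')\longrightarrow\cdots,\]
and by (2), $W'$ has the homology of $S^{2k}$. The part of $K$ outside the $N_v$, together with the cones over the sets $\partial N_v\cap K$, is a PL copy of $K$ in $W'$. Lemma~\ref{lem:fary} now gives $\Sigma$.

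In degrees at most $k+1$, the ring $\fld[K]$ agrees with the polynomial ring in $m$ variables. The cokernel in the theorem is the degree $k+1$ part of the quotient of $\fld[\Sigma]$ by $2k+2$ linear forms. It therefore maps onto the degree $k+1$ part of a polynomial ring in at least $m-2k-2$ variables. That space has dimension at least $\binom{m-k-2}{k+1}$.
\end{proof}

\subsection{The van Kampen obstruction: a reminder}
Let $Z$ be a finite $k$-complex with oriented $k$-simplices, and put $\varepsilon=(-1)^k$. For $k$-cochains $a$ and $b$, define a bilinear form on $k$-chains by
\[a\circ b=a\otimes b+\varepsilon\, b\otimes a .\]
We call a bilinear form
\begin{itemize}
\item \Defn{even} if it is a sum of forms $a\circ b$ with $a,b$ integral. Equivalently, it is integral, $\varepsilon$-symmetric, and even on the diagonal. We use this word for forms on any lattice.
\item \Defn{local} if it vanishes on every pair of disjoint $k$-simplices.
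\item \Defn{negligible} if it is the sum of a local form and of forms $a\circ b$ in which $b$ is integral and $a$ is the coboundary of an integral cochain.
\end{itemize}

Let $f$ be a general position map from $Z$ to an oriented PL $2k$-manifold. Define $V_f(\sigma,\tau)$ to be the intersection number $f(\sigma)\cdot f(\tau)$ if $\sigma$ and $\tau$ are disjoint $k$-simplices, and $0$ otherwise. The form $V_f$ is even, and its class modulo negligible forms is the van Kampen obstruction of $f$. We use two classical facts.
\begin{enumerate}
\item[(V1)] If the target is $\R^{2k}$, then $2V_f$ is negligible. Indeed, the class does not depend on $f$, and a reflection changes its sign. See \cite[Section 1.2]{PT}.
\item[(V2)] If $k\ge3$, the target is closed and simply connected, and $V_f$ is negligible, then $f$ is homotopic to a PL embedding. This is the theorem of van Kampen, Shapiro and Wu for manifold targets, proved by finger moves and Whitney moves. See \cite{Harris,Johnson} and the proof of \cite[Theorem 6]{PT}.
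\end{enumerate}

We also need a standard fact about lattices. A \Defn{hyperbolic plane}, over $\Z$ or $\Q$, has a basis $\xi,\eta$ with $\xi\cdot\xi=\eta\cdot\eta=0$, $\xi\cdot\eta=1$ and $\eta\cdot\xi=\varepsilon$.

\begin{lem}\label{lem:lattice}
Let $E$ be an orthogonal sum of $q$ rational hyperbolic planes. Every even lattice of full rank in $E$ is contained in an orthogonal sum of $q$ integral hyperbolic planes.
\end{lem}

\begin{proof}
All even lattices containing the given one lie in its dual, so there is a maximal one, $H$. Choose a primitive $\xi\in H$ with $\xi\cdot\xi=0$, and write $\xi\cdot H=c\Z$ with $c>0$. The lattice $H+\Z\,\xi/c$ is even, so $c=1$ by maximality. Choose $\eta\in H$ with $\xi\cdot\eta=1$, and subtract $\frac12(\eta\cdot\eta)\xi$ from it. Then $\xi$ and $\eta$ span an integral hyperbolic plane, which is an orthogonal summand of $H$. Its complement is a maximal even lattice in a space that is hyperbolic by Witt cancellation. We conclude by induction.
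\end{proof}

\subsection{Halving the obstruction}

\begin{proof}[\textbf{Proof of Proposition~\ref{prp:bouquets}}]
\emph{Step 1: a local expression.} Choose a general position map $f_0\colon K\to\R^{2k}$ and put $V=V_{f_0}$. By (V1), we can subtract from $2V$ a sum of forms $a\circ b$, with $a$ an integral coboundary and $b$ integral, so that the difference is local. The difference is also even. Hence it equals $\sum_{j=1}^qa_j\circ b_j$, where $a_j$ and $b_j$ are, up to sign, the indicator cochains of two $k$-simplices with a common vertex $v_j$. The two simplices may coincide. Coboundaries vanish on cycles, so
\begin{equation}\label{eq:half}
V=\frac12\sum_{j=1}^qa_j\circ b_j\qquad\text{on pairs of $k$-cycles.}
\end{equation}

\emph{Step 2: attaching spheres.} For each $j$, attach to $K$ two copies $S_j,S_j'$ of the boundary of a $(k+1)$-simplex, identifying one vertex of each with $v_j$. Call the resulting complex $Z$. Let $Y_v$ be the union of $v$ and the spheres attached at $v$. Let $s_j$ be the indicator cochain of one facet of $S_j$ containing $v_j$, and define $s_j'$ likewise.

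Extend $a_j$, $b_j$ and $V$ to $Z$ by zero. Then \eqref{eq:half} holds on the group $\mathcal Z$ of integral $k$-cycles of $Z$. Extend $f_0$ by mapping each new sphere to the boundary of a small $(k+1)$-simplex that meets the rest of the image only in its vertex $f_0(v_j)$. This creates no double points, so we still have $V=V_{f_0}$.

\emph{Step 3: the manifold.} Let $E$ be the orthogonal sum of $q$ rational planes with bases $\xi_j,\eta_j$ of isotropic vectors, where $\xi_j\cdot\eta_j=\frac12$ and $\eta_j\cdot\xi_j=\frac\varepsilon2$. Each of these planes is hyperbolic over $\Q$. Define
\[\psi_0\colon C_k(Z;\Z)\longrightarrow E,\qquad\psi_0=\sum_j(a_j+2s_j)\,\xi_j+(b_j+2s'_j)\,\eta_j .\]
The form of $E$ pulls back under $\psi_0$ to
\[\frac12\sum_ja_j\circ b_j+\Lambda,\qquad\text{where}\quad\Lambda=\sum_j\bigl(a_j\circ s_j'+s_j\circ b_j+2\,s_j\circ s_j'\bigr).\]
The form $\Lambda$ is even. It is also local, since all simplices in its $j$-th term contain $v_j$. By \eqref{eq:half}, the pullback agrees on $\mathcal Z$ with the even form $V+\Lambda$. So $\psi_0(\mathcal Z)$ is an even lattice. It has full rank, because with suitable orientations
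\begin{equation}\label{eq:classes}
\psi_0(S_j)=2\xi_j,\qquad\psi_0(S_j')=2\eta_j .
\end{equation}
By Lemma~\ref{lem:lattice}, it lies in a sum $H\subset E$ of $q$ integral hyperbolic planes. Let $W$ be the connected sum of $q$ copies of $S^k\times S^k$. We identify $H_k(W;\Z)$, with its intersection form, with $H$.

\emph{Step 4: the embedding.} The group $\mathcal Z$ is a direct summand of $C_k(Z;\Z)$. Choose a projection $r$ onto it, and put $\psi=\psi_0r$, which takes values in $H$. Let $G(\sigma,\tau)=\psi(\sigma)\cdot\psi(\tau)$. Write $V+\Lambda=\sum_ic_i\circ c_i'$ with integral cochains $c_i,c_i'$. Then $G=\sum_i(c_ir)\circ(c_i'r)$, and so
\[V+\Lambda-G=\sum_i\Bigl((c_i-c_ir)\circ c_i'+\varepsilon\,(c_i'-c_i'r)\circ(c_ir)\Bigr).\]
The cochains $c_i-c_ir$ and $c_i'-c_i'r$ vanish on cycles. Since $H_{k-1}(Z;\Z)=0$, they are coboundaries of integral cochains. As $\Lambda$ is local, $V-G$ is negligible. By (V1), so is $V+G$.

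Regard $f_0$ as a map into a ball in $W$. By the Hurewicz theorem, each class $\psi(\sigma)$ is represented by a map of $S^k$ into the complement of that ball. Put these spheres in general position, and connect each $f_0(\sigma)$ to its sphere by a thin tube along an arc that avoids everything else. The resulting map $f\colon Z\to W$ induces $\psi$ on $k$-cycles and has $V_f=V+G$. By (V2), it is homotopic to a PL embedding.

Property (1) holds by the construction of $Z$. By \eqref{eq:classes}, the embedded spheres have classes $2\xi_j$ and $2\eta_j$. Their Gram matrix is block diagonal, with $q$ blocks $\left(\begin{smallmatrix}0&2\\2\varepsilon&0\end{smallmatrix}\right)$, and the two spheres of a block lie in the same $Y_v$. The blocks are invertible in every characteristic other than $2$, and $H_k(W;\Z)$ is free of rank $2q$. This proves (2).
\end{proof}

\subsection{Undoing subdivisions}
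We adapt the method of \cite{AP}, which reverses a subdivision by contracting edges.

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:fary}}]
Let $K$ be the given complex. Triangulate the ambient polyhedron so that some subdivision of $K$ is a subcomplex. Every subdivision of $K$ is refined by one obtained from $K$ through stellar subdivisions, and a subdivision of a subcomplex extends to the whole complex \cite[Chapter 1]{Zeeman}. So we may assume that an iterated stellar subdivision of $K$ is a subcomplex of a homology $d$-sphere $T$ away from $2$.

By induction it suffices to undo one step. Thus let $K'\subseteq T$ be the stellar subdivision of $K$ at a face $\sigma$ of positive dimension, with new vertex $w$. Fix a vertex $v\in\sigma$. Consider the following condition on a complex:
\begin{equation}\label{eq:link}
\text{if $v,w\notin\alpha$, and $\alpha\cup\{v\}$ and $\alpha\cup\{w\}$ are faces, then $\alpha\cup\{v,w\}$ is a face.}
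\end{equation}
It holds in $K'$. Indeed, the hypotheses give $\sigma\not\subseteq\alpha\cup\{v\}$ and $\alpha\cup\sigma\in K$, and these say that $\alpha\cup\{v,w\}\in K'$.

Let $T'$ be the derived subdivision of $T$ relative to $K'$. It has a vertex $b_\tau$ for each face $\tau\in T\setminus K'$, and its faces are the sets
\[\alpha\cup\{b_{\tau_1},\dots,b_{\tau_i}\},\qquad\alpha\in K',\quad\alpha\subset\tau_1\subsetneq\dots\subsetneq\tau_i,\quad i\ge0 .\]
If $\alpha\cup\{v\}$ and $\alpha\cup\{w\}$ both lie in $\tau_1$, so does their union. Hence $T'$ inherits \eqref{eq:link} from $K'$.

Let $\varphi\colon T'\to\Sigma$ be the simplicial surjection that identifies $w$ with $v$. Then $K\subseteq\Sigma$. Indeed, a face $\alpha$ of $K$ not containing $\sigma$ already lies in $K'$, and one containing $\sigma$ is the image of $(\alpha\setminus\{v\})\cup\{w\}$.

By \eqref{eq:link}, each fibre $\varphi^{-1}(y)$ is a point or a segment. Take coefficients in a field of characteristic different from $2$. The Vietoris--Begle theorem gives $H_\ast(\Sigma)\cong H_\ast(T')$. Together with Alexander duality in $T'$, it also gives
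\[H_i(\Sigma,\Sigma\setminus y)\cong H_i\bigl(T',T'\setminus\varphi^{-1}(y)\bigr)\cong H^{d-i}\bigl(\varphi^{-1}(y)\bigr)\]
for every point $y$. So $\Sigma$ is a homology $d$-sphere away from $2$.
\end{proof}

\subsection{Isotropic elements}
The \Defn{generic Artinian reduction} is the one whose parameters have independent indeterminates as coefficients. For spheres in characteristic $2$, it has no nonzero homogeneous element of square zero up to the middle degree \cite{PP}. This fails for both families of examples.

\begin{cor}\label{cor:iso}
Let $\Sigma$ and $\fld$ be as in Theorem~\ref{thm:odd} with $d=2k$, or as in Theorem~\ref{thm:zero}. Then the generic Artinian reduction of $\fld[\Sigma]$ contains a nonzero element of degree $k$ whose square is zero.
\end{cor}

\begin{proof}
Adjoin a further indeterminate $z_v$ for each vertex $v$, and let $\ell=\sum_vz_v\x_v$. The two theorems apply over the enlarged field, and $\dim\AR^k(\Sigma)=\dim\AR^{k+1}(\Sigma)$. So there is a nonzero polynomial $u$ in the $z_v$, with coefficients in $\AR^k(\Sigma)$, such that $\ell u=0$. Differentiating with respect to $z_v$ and multiplying by $u$ gives $\x_vu^2=0$ for all $v$. The socle lies in degree $2k+1$, so $u^2=0$. The leading coefficient of $u$, in any monomial order on the $z_v$, is the desired element.
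\end{proof}

\section{Outlook and open questions}\label{sec:outlook}

The spheres of Theorem~\ref{thm:odd} come from PL embeddings, and nothing in their construction makes them convex. We do not know whether Theorem~\ref{thm:APP} holds in odd characteristic. A proof would have to use more than $F$-purity and Poincar\'e duality, since our counterexamples have both.

Theorem~\ref{thm:zero} does not produce a non-unimodal $h$-vector. It shows that the numerical $g$-conjecture for rational homology spheres cannot be proved through a Lefschetz element in the face ring, and it would be interesting to know whether that conjecture is true. Our rings are reduced but are not domains, so the conjecture of Stanley and Hibi on standard graded Gorenstein domains (see \cite[Conjecture 1.1]{HM}) is not affected.

Finally, Corollary~\ref{cor:num} is strongest when the defect is small. Without the Gorenstein hypothesis, unimodality can fail even for IDP polytopes \cite{Ferroni}. With it, defect at most one suffices. Does every smooth reflexive polytope have defect at most one? This asks for less than the integer decomposition property, and it would already imply unimodality.

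\end{document}
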